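\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}

\title{Disjoint Paths with Forbidden Labels\\ in Group-Labeled Digraphs of Bounded Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a digraph with $k$ pairs of terminals whose arcs carry labels from an abelian group.
We look for vertex-disjoint paths joining the pairs such that the label sum of the $i$th path avoids a given finite set $F_i$.
In planar digraphs, polynomial-time algorithms are known for fixed $k$ without labels (Schrijver, 1994) and for a single path of prescribed parity (Nedev, 1999).

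We solve the problem in polynomial time whenever $k$, the sizes of the sets $F_i$, and the genus of the digraph are bounded; the group is arbitrary.
In particular, for every fixed $m$, one can find a path, a cycle, or $k$ disjoint paths of prescribed lengths modulo $m$ in a planar digraph in polynomial time.
The proof carries the prefix-sum argument of Garamv\"olgyi, Mizutani, Oki, Schwarcz, and Yamaguchi from matroid bases to flows on surfaces.
\end{abstract}

\section{Introduction}

Let $D=(V,A)$ be a digraph and let $\psi\colon A\to\Gamma$ be a labeling by an abelian group.
The \emph{label} $\psi(P)$ of a path $P$ is the sum of the labels of its arcs, and $P$ is \emph{$F$-avoiding} for a set $F\subseteq\Gamma$ if $\psi(P)\notin F$.
With $\Gamma=\Z_m$, this can prescribe the length of $P$ modulo $m$.
With $\Gamma=\R$, it can exclude finitely many lengths, for weights of either sign.
Given distinct \emph{terminals} $s_1,t_1,\dots,s_k,t_k$, a \emph{linkage} is a tuple $(P_1,\dots,P_k)$ of vertex-disjoint paths in which $P_i$ leads from $s_i$ to $t_i$.

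In general digraphs, it is NP-complete to decide whether there is a linkage for $k=2$~\cite{FHW}, and also whether there is an $s$--$t$ path of even length~\cite{LP}.
Arkin, Papadimitriou, and Yannakakis~\cite{APY} studied paths and cycles for arbitrary moduli; see~\cite{Amarilli} for a survey.
Planarity is known to remove each of the two obstacles on its own, which leads to the following question.

\begin{question}\label{q:main}
Fix $k$ and $m$.
Given a planar digraph, or more generally a digraph of bounded genus, can one find in polynomial time a linkage whose $k$ paths have prescribed lengths modulo $m$?
\end{question}

The answer is known to be positive for (i) $m=1$, by Schrijver~\cite{Schrijver}, and (ii) $k=1$ and $m=2$ in the plane, by Nedev~\cite{Nedev}.
Chauhan, Datta, Gupta, and Sharma~\cite{CDGS} extended (ii) to digraphs that exclude a single-crossing graph as a minor.
For this they needed three disjoint paths of prescribed total parity in a planar digraph, a problem they solved under additional restrictions.
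For cycles in planar digraphs, Galluccio and Loebl~\cite{GL} handled the case of one forbidden residue.
To our knowledge, Question~\ref{q:main} was open for one path and $m=3$ in the plane, for two paths and $m=2$ in the plane, and for one path and $m=2$ on the torus.

Our approach comes from matroids.
Garamv\"olgyi, Mizutani, Oki, Schwarcz, and Yamaguchi~\cite{GMOSY}, building on~\cite{HIMOS}, bound the distance from an arbitrary basis to a basis avoiding some forbidden labels as follows.
Between two distant bases they find a long sequence of exchanges, any interval of which can be carried out.
The pigeonhole principle, applied to prefix sums, then gives an interval that respects all constraints and brings the two bases closer.
We show that linkages on a surface admit such sequences too.

\paragraph{Our contributions.}
We answer Question~\ref{q:main} positively, in a stronger form.

\begin{theorem}\label{thm:main}
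Fix $g$, $k$, and $q$.
Given a digraph $D=(V,A)$ of genus at most $g$ with $k$ pairs of terminals, one can compute in polynomial time a list of linkages with the following property.
For $i\in[k]$, let $\psi_i\colon A\to\Gamma_i$ be any labeling by an abelian group and let $F_i\subseteq\Gamma_i$ satisfy $|F_i|\le q$.
If some linkage satisfies $\psi_i(P_i)\notin F_i$ for all $i\in[k]$, then some linkage in the list does.
\end{theorem}

The list does not depend on the labels, so group operations are needed only to scan it.

\begin{corollary}\label{cor:finite}
Fix $g$, $h$, $k$, and a finite abelian group $\Gamma$.
In a $\Gamma$-labeled digraph that has genus at most $g$ after deleting at most $h$ vertices, one can find in polynomial time a linkage whose $k$ paths have prescribed labels, or a cycle of prescribed label, if one exists.
\end{corollary}

Unless $\mathrm{P}=\mathrm{NP}$, none of the three parameters in Theorem~\ref{thm:main} can be part of the input.
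This follows from~\cite{LP} for $g$, from~\cite{Lynch} for $k$, and from the hardness of Hamiltonian paths in planar digraphs~\cite{GJS} for $q$.

The proof has two parts.
The first treats families of linkages that are closed under rerouting a single path.
We describe linkages by potentials with values in a free group, following Schrijver~\cite{Schrijver}, and take a member of the family that is as close as possible to a base point.
Any step towards the base point must then move several paths at once, around a non-contractible curve.
Many such steps would give interchangeable exchanges in disjoint annuli, so the argument of~\cite{GMOSY} bounds their number.

The second part does not depend on the topology of the surface.
It attaches a bounded number of bypasses to a solution so that the resulting larger linkage belongs to such a closed family, every member of which contains a solution.

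\paragraph{Related work.}
In undirected graphs, linkages with prescribed labels in a fixed finite abelian group can be found in polynomial time~\cite{Huynh,LY}, and so can a path avoiding two labels~\cite{KKY}.
In general digraphs with positive weights, Chen, Wein, and Zhang~\cite{CWZ} find a path whose length differs from the minimum.
The unlabeled problem in planar digraphs is fixed-parameter tractable in $k$~\cite{CMPP}.
The proximity conjecture for matroids studied in~\cite{GMOSY} has since been proved by Liu, Oki, and Xu~\cite{LOX}; we do not use their theorem.

Besides~\cite{GMOSY}, we borrow the following ideas.
Homologous flows, their enumeration, and the prefix order on potentials are due to Schrijver~\cite{Schrijver}.
Recovering a solution from boundedly many guessed values is in the spirit of the algorithms for constraint satisfaction with a modular constraint in~\cite{BGG}.
Adjusting a residue by bypasses placed in series is a classical device; see, e.g.,~\cite{Thomassen}.

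\paragraph{Organization.}
Section~\ref{sec:prelim} collects the tools.
Section~\ref{sec:proximity} proves the proximity theorem and derives an algorithm for closed families.
Section~\ref{sec:reduction} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:finite}.
Section~\ref{sec:conclusion} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$.
Digraphs have no loops but may have parallel arcs.
Paths and cycles are directed and simple.
The \emph{genus} of a digraph is the orientable genus of its underlying graph; for fixed genus, an embedding can be found in polynomial time~\cite{Mohar}.

The next lemma is~\cite[Lemma~5.2]{GMOSY}, stated for sequences and with a weaker constant that allows a short proof.

\begin{lemma}[see~\cite{GMOSY}]\label{lem:prefix}
Let $m\ge1$ and $\ell=3\cdot m!$.
For $t\in[m]$, let $\beta_t\ne f_t$ and $\delta_{t,1},\dots,\delta_{t,\ell}$ be elements of an abelian group $\Gamma_t$.
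Then there is a nonempty interval $I\subseteq[\ell]$ such that $\beta_t+\sum_{j\in I}\delta_{t,j}\ne f_t$ for all $t\in[m]$.
\end{lemma}
\begin{proof}
Otherwise, color each pair $a<b$ in $\{0,\dots,\ell\}$ by some $t$ with $\delta_{t,a+1}+\dots+\delta_{t,b}=f_t-\beta_t$.
Every $m$-coloring of the pairs of $3\cdot m!$ points has a monochromatic triangle~\cite{GG}.
Such a triangle gives $2(f_t-\beta_t)=f_t-\beta_t$, so $f_t=\beta_t$, a contradiction.
\end{proof}

A \emph{bypass} of a path $P$ is a path from a vertex $u$ of $P$ to a later vertex $v$ of $P$ that has no arc and no internal vertex on $P$.
To \emph{take} the bypass is to substitute it for $P[u,v]$.

\begin{lemma}\label{lem:bypass}
If $P$ and $P'$ are paths with the same ends, then $P$ can be turned into $P'$ by repeatedly taking a bypass contained in $P'$.
\end{lemma}
\begin{proof}
Follow $P'$ from the end of the longest common initial segment until it meets $P$ again.
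This is a bypass, and taking it lengthens the common initial segment.
\end{proof}

Let $G_r$ be the free group on $x_1,\dots,x_r$.
Its elements are reduced words in the \emph{letters} $x_i^{\pm1}$.
We view them as the vertices of the \emph{Cayley tree}, in which $w$ is adjacent to $wx_i^{\pm1}$; left multiplications are automorphisms of this tree.
The \emph{median} of three words is the vertex common to the three paths between them.
The median of $1$, $u$, and $v$ is the longest common prefix $u\wedge v$.

\begin{lemma}\label{lem:median}
Let $c\in G_r$, and let $S$ consist of $1$ and some letters.
Then $\{(u,v): u^{-1}cv\in S\}$ is closed under coordinatewise medians.
\end{lemma}
\begin{proof}
We may assume $c=1$.
Let $(u,v)$ be the median of three pairs $(u_j,v_j)$ in the relation, and suppose $u\ne v$.
At least two of the $u_j$ lie on the side of $u$ of the first edge of the $u$--$v$ path, and at least two of the $v_j$ lie on the side of $v$ of its last edge.
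So for some $j$, the $u_j$--$v_j$ path contains the $u$--$v$ path.
As the former has length at most one, $(u,v)=(u_j,v_j)$.
\end{proof}

We use two further known facts.
First, a constraint satisfaction problem with explicitly listed unary and binary relations, all closed under one majority operation, is solvable in polynomial time~\cite{JCC}.
The median is a majority operation.
Second, consider pairwise disjoint non-contractible simple closed curves on an orientable surface of genus at most $g$ with $2r\ge2$ punctures.
They fall into at most $3g+4r$ homotopy classes, and the curves of one class can be ordered so that consecutive ones bound puncture-free annuli with disjoint interiors; see~\cite{FM}.

\section{Proximity Theorem for Flows on Surfaces}\label{sec:proximity}

A \emph{restricted instance} consists of a digraph $D=(V,A)$, terminals $s_1,t_1,\dots,s_r,t_r$, and sets $A_1,\dots,A_r\subseteq A$.
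We require that each terminal be incident with exactly one arc of $A_1\cup\dots\cup A_r$, which leaves it in the case of $s_i$ and enters it in the case of $t_i$.
In a linkage of such an instance, $P_i$ may use only arcs of $A_i$.

A \emph{constraint} has the form $\lambda(P)\ne f$, where $\lambda$ maps $[r]\times A$ to an abelian group, $f$ is a group element, and $\lambda(P)=\sum_i\sum_{a\in P_i}\lambda(i,a)$.
A family of linkages is \emph{$m$-defined} if it consists of all linkages satisfying some list of at most $m$ constraints.
It is \emph{closed} if it contains every linkage that differs from one of its members in a single path.
In this section, we prove the following theorem.

\begin{theorem}\label{thm:closed}
Fix positive integers $g$, $r$, and $m$.
Given a restricted instance of genus at most $g$, one can compute in polynomial time a list of linkages that meets every nonempty closed $m$-defined family.
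\end{theorem}

By adding arcs that lie in no $A_i$, we may assume that $D$ is connected and embedded in an orientable surface $\Sigma$ of genus at most $g$, with every face an open disc.

\subsection{Flows and potentials}

Let $\varphi\colon A\to G_r$.
The \emph{word} $\varphi(\pi)$ of a curve $\pi$ is the product, over its crossings with arcs $a$, of $\varphi(a)$ for a crossing from left to right and of $\varphi(a)^{-1}$ for the opposite one.
We call $\varphi$ \emph{conservative} if a small circle around a non-terminal vertex has word $1$, and a small circle around $s_i$ or $t_i$ has a word conjugate to $x_i^{\pm1}$.
In this case, words are invariant under homotopies that avoid the terminals and fix the ends.
In particular, they are defined also for curves through non-terminal vertices.

A \emph{link} is a short curve from a face to a face of one of two kinds.
An \emph{arc link} crosses one arc.
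A \emph{vertex link} passes through a non-terminal vertex, from one corner at that vertex to another.
For an arc link $\pi$ crossing $a$ from left to right, let $S_\pi=\{1\}\cup\{x_i: a\in A_i\}$, and let its reverse have the set of inverses.
For a vertex link $\pi$, let $S_\pi$ consist of $1$ and all letters.
A \emph{flow} is a conservative $\varphi$ with $\varphi(\pi)\in S_\pi$ for every link $\pi$.
An arc with $\varphi(a)=x_i$ has \emph{color} $i$, and an arc with $\varphi(a)=1$ is \emph{uncolored}.
A linkage $P$ gives a flow $\varphi_P$ by coloring $P_i$ with $i$.

Consider a flow at a non-terminal vertex.
The words of the links from one fixed corner are pairwise at distance at most one in the Cayley tree.
Hence
\begin{equation}\label{eq:two}
\text{the links from one corner have words in $\{1,c\}$ for a single letter $c$.}
\end{equation}
It follows that the color classes are vertex-disjoint.
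Class $i$ has equal in- and out-degree everywhere except at $s_i$ and $t_i$, so it contains an $s_i$--$t_i$ path.
Thus every flow \emph{contains} a linkage, possibly more than one, and possibly along with cycles.
Since the paths can be replaced one at a time,
\begin{equation}\label{eq:all}
\text{a closed family contains all or none of the linkages contained in a given flow.}
\end{equation}

A \emph{potential} $p$ assigns a word to each face.
Let $\varphi^p(a)=p(R)^{-1}\varphi(a)p(R')$, where $R$ and $R'$ are the faces to the left and right of $a$.
Then $\varphi^p(\pi)=p(R)^{-1}\varphi(\pi)p(R')$ for every curve $\pi$ from a face $R$ to a face $R'$, and $\varphi^p$ is conservative if $\varphi$ is.
The following lemma is essentially due to Schrijver; a proof is given in Appendix~\ref{sec:enum}.

\begin{lemma}[see~\cite{Schrijver}]\label{lem:enum}
Given faces $R_0$ and $R_1$, possibly equal, one can list in polynomial time conservative functions such that every linkage $P$ satisfies $\varphi_P=\varphi^p$ for a listed $\varphi$ and a potential $p$ with $p(R_0)=p(R_1)=1$.
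\end{lemma}

A \emph{chart} consists of a flow $\varphi$ and, for each face $R$, a finite set $U_R\ni1$ of words closed under taking prefixes.
Its \emph{solution set} is
\[
X=\{p: p(R)\in U_R\text{ for all $R$, and $\varphi^p$ is a flow}\}.
\]
By Lemma~\ref{lem:median}, $X$ is defined by unary and binary relations closed under medians.
The potential identically equal to $1$ lies in $X$ and serves as the base point.
Hence $X$ is closed under pointwise $\wedge$.
We write $p'\le p$ if $p'(R)$ is a prefix of $p(R)$ for all $R$, and call $\varphi^p$ the \emph{flow of} $p$.

\begin{lemma}\label{lem:charts}
One can compute in polynomial time a list of charts such that, for every linkage $P$, the flow $\varphi_P$ is the flow of a solution of one of them.
\end{lemma}
\begin{proof}
Fix a face $R_0$ and, for each face $R$, a curve $\pi_R$ from $R_0$ to $R$ along a spanning tree of the dual graph.
Let $W_R$ be the set of words of $\pi_R$ under the functions listed by Lemma~\ref{lem:enum} for $(R_0,R)$.
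Then $\varphi_P(\pi_R)\in W_R$ for every linkage $P$.

For each $\varphi$ listed for $(R_0,R_0)$, let $U_R$ consist of the prefixes of the words $\varphi(\pi_R)^{-1}w$ with $w\in W_R$.
If $\varphi_P=\varphi^p$ and $p(R_0)=1$, then $p(R)=\varphi(\pi_R)^{-1}\varphi_P(\pi_R)\in U_R$.
Using Lemma~\ref{lem:median} and~\cite{JCC}, we search for a potential $p_0$ with values in the sets $U_R$ such that $\varphi^{p_0}$ is a flow.
If one exists, we output $\varphi^{p_0}$ and the sets $p_0(R)^{-1}U_R$.
These sets are subtrees containing $1$, so they are closed under taking prefixes.
Finally, $\varphi^p=(\varphi^{p_0})^{p_0^{-1}p}$.
\end{proof}

\subsection{Steps towards the base point}

Fix a chart and $p\in X$, and let $\chi=\varphi^p$.
The \emph{support} of a solution $p'\le p$ is the set of faces on which it differs from $p$.
A \emph{predecessor} of $p$ is a maximal element of $\{p'\in X:p'<p\}$.
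For a set $J$ of faces, let $\overline J\subseteq\Sigma$ be the union of their closures.

\begin{lemma}\label{lem:support}
Distinct predecessors have disjoint supports.
If $J$ is the support of a predecessor, then $\overline J$ is connected.
\end{lemma}
\begin{proof}
Let $p'$ and $p''$ be distinct predecessors.
The median of $p,p',p''$ lies in $X$ and takes the longer of $p'(R)$ and $p''(R)$ on each face.
By maximality it equals $p$, so the supports are disjoint.

If $\overline J$ is disconnected, then $J$ splits into two nonempty parts with no link between them.
Take the values of the predecessor on one part and those of $p$ elsewhere.
This gives a solution strictly between the two, a contradiction.
\end{proof}

If $p(R)\ne1$, let $z(R)$ be the inverse of the last letter of $p(R)$.
A solution $p'\le p$ can be written as $p'(R)=p(R)y(R)$, and its flow is $\chi^y$.
The word $y(R)$ begins with $z(R)$ on the support and equals $1$ elsewhere.
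A \emph{push} is a link $\pi$ starting in a face $R$ with $p(R)\ne1$ such that $\chi(\pi)\notin\{1,z(R)\}$.

\begin{lemma}\label{lem:push}
Let $J$ be the support of a solution $p'\le p$, and let $\pi$ be a link from $R\in J$ to $R'$.
\begin{enumerate}[label=\upshape(\arabic*)]
\item If $\pi$ is a push, then $R'\in J$ and $z(R')=\chi(\pi)^{-1}$.
\item If $\chi(\pi)=1$ and $R'\in J$, then $z(R')=z(R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c=\chi(\pi)$.
Since $\chi^y$ is a flow, $y(R)$ and $c\,y(R')$ are at distance at most one.
Thus they cannot both be nonempty with different first letters.
This gives (2).
In (1), it shows that $c\,y(R')$ does not begin with $c$, so $y(R')$ begins with $c^{-1}$.
\end{proof}

Let $J$ be the support of a predecessor.
A \emph{core} of this predecessor is a simple closed curve that runs through faces of $J$ and moves from each face to the next by a push or across an uncolored arc, such that the words of its pushes spell a nonempty cyclically reduced word.
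A core avoids the terminals.
As its word is not $1$, it is non-contractible in $\Sigma$ punctured at the terminals.

\begin{lemma}\label{lem:core}
If a predecessor has no core, then its flow differs from $\chi$ in only one color class.
\end{lemma}
\begin{proof}
Write the predecessor as $py$ and let $J$ be its support.
Partition $J$ into \emph{blocks}, the components under adjacency across uncolored arcs.
By Lemma~\ref{lem:push}(2), $z$ is constant on each block.

Suppose first that no push starts in some block $Z$, and let $z$ be the letter of $Z$.
Let $y'$ equal $z$ on $Z$ and $1$ elsewhere.
We check that $\chi^{y'}$ is a flow.
By symmetry under reversal, it suffices to consider a link $\pi$ from $R\in Z$ to a face $R'$.
Its word $c=\chi(\pi)$ lies in $\{1,z\}$.
\begin{itemize}
\item If $R'\in Z$, then also $c^{-1}\in\{1,z\}$. So $c=1$, and the new word is $1$.
\item If $R'\notin Z$ and $c=z$, the new word is $1$.
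\item If $R'\notin Z$ and $c=1$, the new word is $z^{-1}$. This is allowed for a vertex link. For an arc link we have $R'\notin J$, so $y(R)^{-1}\in S_\pi$, which forces $y(R)=z$ and $z^{-1}\in S_\pi$.
\end{itemize}
Thus $py'\in X$ and $py\le py'<p$, so $y=y'$.
Every change above is between $1$ and $z^{\pm1}$, so only one color class changes.

Now suppose that a push starts in every block.
By Lemma~\ref{lem:push}(1), the pushes define a digraph on the blocks, possibly with loops, in which every block has an outgoing arc.
Take a shortest cycle.
A push with word $c$ ends in a block with letter $c^{-1}$, so the word of the next push is not $c^{-1}$.
Hence the cycle spells a cyclically reduced word.
In particular, it does not cross an arc twice.

Nor do two of its pushes pass through the same vertex.
Suppose they do, and let the first have word $c$.
By~\eqref{eq:two}, the link from the start of the first to the start of the second has word $c$ or $1$.
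In the former case that link is a push, so the second push starts in a face with letter $c^{-1}$ and has word $c^{-1}$, which is impossible.
In the latter case, the link from the start of the first push to the end of the second has word $c$.
It is therefore a push, and it shortens the cycle.

Joining consecutive pushes through distinct faces of their common block now gives a core.
\end{proof}

\begin{lemma}\label{lem:disjoint}
Let $J$ and $J'$ be the supports of distinct predecessors.
Every core of the first is disjoint from $\overline{J'}$.
\end{lemma}
\begin{proof}
The core visits only faces of $J$ and crosses only arcs that have faces of $J$ on both sides.
It remains to consider a vertex $v$ traversed by one of its pushes, which leads from $R\in J$ to $R''\in J$ with word $c$.
Suppose that some corner at $v$ belongs to a face $R'\in J'$.
By~\eqref{eq:two}, the link from the start of the push to this corner has word $c$ or $1$.
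If it is $c$, then this link is a push and $R'\in J$, a contradiction.
If it is $1$, apply Lemma~\ref{lem:push}(2) to the meet of the two predecessors, whose support is $J\cup J'$.
We get $z(R')=z(R)$.
So the link from this corner to the end of the push is itself a push, and $R''\in J'$, again a contradiction.
\end{proof}

\subsection{Interchangeable exchanges}

The next lemma takes the place of the interchangeable orderings of bases in~\cite{GMOSY}.

\begin{lemma}\label{lem:exchange}
Suppose that at least $3\ell(3g+4r)$ predecessors of $p$ have cores.
Then there are a linkage $P$ contained in $\chi$ and linkages $P^I$ for $\emptyset\ne I\subseteq[\ell]$ such that each $P^I$ is contained in the flow of a solution smaller than $p$, and
\begin{equation}\label{eq:add}
\lambda(P^I)=\lambda(P)+\sum_{j\in I}\bigl(\lambda(P^{\{j\}})-\lambda(P)\bigr)
\end{equation}
for every map $\lambda$ from $[r]\times A$ to an abelian group.
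\end{lemma}
\begin{proof}
Choose one core for each of these predecessors.
By Lemma~\ref{lem:disjoint}, the cores are pairwise disjoint.
So $3\ell$ of them are homotopic in the punctured surface, say $\gamma_1,\dots,\gamma_{3\ell}$ in this order.
Let $\Lambda_j$ be the closed annulus that is bounded by $\gamma_{3j-2}$ and $\gamma_{3j}$ and contains $\gamma_{3j-1}$.
These annuli are disjoint and contain no terminal.
Let $p_j=py_j$ be the predecessor with core $\gamma_{3j-1}$.
By Lemmas~\ref{lem:support} and~\ref{lem:disjoint}, the closure of its support lies in the interior of $\Lambda_j$.

Call the points at which the pushes of $\gamma_{3j-2}$ and $\gamma_{3j}$ meet $D$ the \emph{gates} of $\Lambda_j$.
We regard the arcs crossed by these curves as subdivided, so that all gates are vertices.
Let $H$ and $H'$ be the digraphs formed by the arcs in $\Lambda_j$ that are colored by $\chi$ and by $\chi^{y_j}$, respectively.
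The two flows agree on all arcs meeting the boundary of $\Lambda_j$, and both digraphs meet the boundary exactly in the gates.

\begin{claim}
The gates can be partitioned into ordered pairs $(u,v)$ such that, in each of $H$ and $H'$, the vertices $u$ and $v$ lie in a weak component that contains a $u$--$v$ path and no other gate.
\end{claim}
\begin{proof}
The word of a push is a single letter.
So at each gate, out-degree minus in-degree is $\pm1$, with the same sign in $H$ and $H'$.
At every other vertex it is $0$.

Lift everything to the universal cover of $\Lambda_j$, an infinite strip.
Fix a point on its boundary, inside a face.
For a point $\xi$ in a face, let $h(\xi)$ be the word under $\chi$ of a curve in the strip from the fixed point to $\xi$.
This is well defined because the strip is simply connected and has no terminals.
The values of $h$ on the two sides of a colored arc form an edge of the Cayley tree.
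By~\eqref{eq:two}, this edge is the same for all arcs at a vertex, and hence for all arcs of a weak component.

Along either boundary line, $h$ follows a path in the tree without backtracking, since the word of a core is cyclically reduced.
So distinct gates on one line have distinct edges, and a component has at most one gate on each line.
In particular, no nontrivial deck transformation preserves a component that has a gate.
Such a component is therefore a finite copy of a component of $H$.
Counting degrees shows that it has exactly two gates, of opposite signs, and contains a path from the positive one to the negative one.
The partner of a gate is thus the unique gate on the other line with the same edge.

For $\chi^{y_j}$, the function $h$ is multiplied on the right by $y_j$, which equals $1$ along the boundary.
So the same argument gives the same pairs for $H'$.
\end{proof}

For each pair of gates choose such a path in $H$, its \emph{old strand}, and such a path in $H'$, its \emph{new strand}.
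The two have the same color.
The old strands are pairwise disjoint, and so are the new ones.

Uncolor all arcs in the annuli that are not on old strands.
Class $i$ still has equal in- and out-degree except at $s_i$ and $t_i$, so the remaining colored arcs contain a linkage $P$.
It uses each old strand entirely or uses none of its arcs.
Obtain $P^I$ by replacing, for every $j\in I$, the old strands used in $\Lambda_j$ by the corresponding new strands.
This is a linkage contained in the flow of $\bigwedge_{j\in I}p_j$.
The replacements take place in disjoint annuli, so~\eqref{eq:add} holds.
\end{proof}

We can now prove the proximity theorem.
Set $\ell=3\cdot m!$ and $d=3\ell(3g+4r)$.

\begin{theorem}\label{thm:proximity}
Let $\cA$ be a closed $m$-defined family.
Let $p$ be minimal among the solutions of a chart whose flow contains a member of $\cA$.
Then $p$ has fewer than $d$ predecessors.
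\end{theorem}
\begin{proof}
By~\eqref{eq:all}, every linkage contained in the flow of $p$ belongs to $\cA$.
If some predecessor had no core, then by Lemma~\ref{lem:core} its flow would contain a linkage differing from one of these in at most one path.
That linkage would belong to $\cA$, against the minimality of $p$.
So every predecessor has a core.

Suppose that there are at least $d$ predecessors, and take $P$ and $P^I$ from Lemma~\ref{lem:exchange}.
Then $P\in\cA$.
Let $\lambda_t(\cdot)\ne f_t$ be the constraints defining $\cA$; adding trivial ones, we may assume that there are exactly $m$.
Apply Lemma~\ref{lem:prefix} with $\beta_t=\lambda_t(P)$ and $\delta_{t,j}=\lambda_t(P^{\{j\}})-\lambda_t(P)$.
By~\eqref{eq:add}, we obtain a nonempty interval $I$ with $P^I\in\cA$.
This again contradicts minimality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
For each chart of Lemma~\ref{lem:charts}, try all ways of prescribing the potential on fewer than $d$ faces.
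The solutions with the prescribed values are closed under $\wedge$, so if there are any, there is a least one.
We find it by testing for each face $R$ and each $w\in U_R$, using~\cite{JCC}, whether one of these solutions has value $w$ on $R$, and taking the shortest such $w$.
We add a linkage contained in its flow to the list.
All this takes polynomial time.

Let $\cA$ be a nonempty closed $m$-defined family.
By Lemma~\ref{lem:charts}, some chart has a solution $p$ as in Theorem~\ref{thm:proximity}.
Pick one face from the support of each predecessor of $p$, and prescribe the values of $p$ on these faces.
The least solution with these values is at most $p$.
If it were smaller, it would lie below a predecessor and so violate a prescribed value.
Hence it is $p$, and by~\eqref{eq:all} the linkage added to the list belongs to $\cA$.
\end{proof}

\section{From Forbidden Labels to Closed Families}\label{sec:reduction}

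In this section, we prove Theorem~\ref{thm:main}.
The linkages that avoid the forbidden labels need not form a closed family, since rerouting a path can change its label.
Our remedy is to add the offending bypass to the linkage, and to make an extremal choice after which no further bypass is harmful.

We may assume $q\ge1$.
Fix a linear order on the arcs of $D$.
A \emph{theta} on the path $P_i$ of a linkage consists of a bypass $B$ of $P_i$ that avoids the other paths, together with the subpath $P_i[u,v]$ between the ends of $B$.
These are its two \emph{branches}.
Its \emph{difference} is $\psi_i(B)-\psi_i(P_i[u,v])$, and its \emph{top} is the largest arc on its branches.

Consider one index $i$ and drop it from $\psi_i$, $\Gamma_i$, and $F_i$.
Let $\Delta=(F-F)\cup\{0\}$, so $|\Delta|\le q^2$.
Call a subgroup of $\Gamma$ \emph{small} if it is contained in $\Delta$.
There are at most $\tau=2^{q^2}$ small subgroups.
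A \emph{level} is a small subgroup or $\Gamma$ itself.
Put $N(\Gamma)=q$, and for every other level $K$ put
\[
N(K)=q\bigl(2\tau(q^2+1)\bigr)^{q^2+1-|K|}.
\]
Then $N(K)\ge2\tau(q^2+1)N(K')$ for any two levels $K\subsetneq K'$.

Let $K$ be a level and let $0\le b\le N(K)$, with $b=0$ if $K=\Gamma$.
We say that $P_i$ is \emph{$(K,b)$-equipped} by a collection of thetas, each assigned one of the roles below, if the following conditions hold.
\begin{enumerate}[label=(E\arabic*)]
\item $\psi(P_i)+K\not\subseteq F$.
\item There are $b$ \emph{outer} thetas, and their differences lie outside $K$.
\item For each small subgroup $H\subsetneq K$, there are $2N(K)-b$ \emph{inner} thetas of \emph{type} $H$, and their differences lie outside $H\cup(\Delta\setminus K)$.
\end{enumerate}
A \emph{system} is a linkage with pairwise vertex-disjoint thetas that equip each of its paths, for some specified pair $(K_i,b_i)$.
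The number of thetas in a system is bounded by a function of $k$ and $q$.
A linkage with $\psi_i(P_i)\notin F_i$ for all $i$ is a system with $K_i=\{0\}$ and $b_i=0$.
The converse holds in the following sense.

\begin{lemma}\label{lem:contains}
In every system, one can take some of the bypasses so that the resulting linkage $P'$ satisfies $\psi_i(P'_i)\notin F_i$ for all $i$.
\end{lemma}
\begin{proof}
The paths can be treated separately.
Let $\delta_1,\dots,\delta_n$ be the differences of the inner thetas on $P_i$.
Put $L_0=\{\psi(P_i)\}$ and $L_j=L_{j-1}\cup(L_{j-1}+\delta_j)$.
Every element of $L_n$ is the label of a path obtained by taking some bypasses.

Suppose that $L_n\subseteq F$.
Then every $\delta_j$ lies in $\Delta$, and hence in $K$ by (E3).
So the stabilizer $H=\{x:L_n+x=L_n\}$ is a small subgroup of $K$.
By (E1), $H\ne K$.
By (E3), at least $N(K)\ge q$ of the $\delta_j$ lie outside $H$.
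Each of them satisfies $|L_j|>|L_{j-1}|$, since otherwise it would stabilize $L_{j-1}$ and therefore $L_n$.
Thus $|L_n|>q$, a contradiction.
\end{proof}

The \emph{rank} of a system is the sequence $(-N(K_1),b_1,\dots,-N(K_k),b_k)$.
A system is \emph{optimal} if its rank is lexicographically largest and, subject to this, the sum of the positions of its tops in the arc order is smallest.

\begin{lemma}\label{lem:cap}
In an optimal system, $b_i<N(K_i)$ for every $i$.
\end{lemma}
\begin{proof}
Suppose that $P_i$ is $(K,N(K))$-equipped, so that $K\ne\Gamma$.
Sort the outer thetas into one class for each difference in $\Delta$ and one class for all differences outside $\Delta$.
Take a largest class, which has at least $N(K)/(q^2+1)$ members, and let $\delta$ be the difference of one of them.
Let $K'=K+\langle\delta\rangle$ if this subgroup is small, and let $K'=\Gamma$ otherwise.
Then $K'\supsetneq K$, and (E1) holds for $K'$.

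Let $H\subsetneq K'$ be small.
Then $H$ does not contain $K+\langle\delta\rangle$.
If $\delta\notin H$, all differences in the chosen class lie outside $H\cup(\Delta\setminus K')$.
Otherwise $H\cap K\subsetneq K$, and the same is true of the $N(K)$ inner thetas of type $H\cap K$, whose differences lie in $K\setminus H$ or outside $\Delta$.
So each of the at most $\tau$ types for $K'$ has at least $2\tau N(K')$ suitable thetas.
We can therefore choose $2N(K')$ for each type without repetition.
This makes $P_i$ a $(K',0)$-equipped path and raises the rank, a contradiction.
\end{proof}

Lemma~\ref{lem:cap} has the following consequence for a $(K,b)$-equipped path of an optimal system.
\begin{itemize}
\item[$(*)$] One cannot obtain an additional theta on this path with difference outside $K$, disjoint from the thetas that are kept, by giving up at most one inner theta.
\end{itemize}
Otherwise we declare the new theta outer and discard inner thetas until each type has lost exactly one, which makes the path $(K,b+1)$-equipped.
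In particular, all inner differences of an optimal system lie in $K$.

The \emph{nodes} of a system are the terminals, the ends of the bypasses, and the ends of the tops.
They cut the union of the paths and bypasses into paths, called \emph{pieces}.
Each top is a piece by itself.
A \emph{relinking} replaces every piece by a path with the same first and last arcs, subject to two rules.
The new paths are internally disjoint and contain no node internally, and a piece in a theta may use no arc larger than the top of that theta.
The result is again a linkage with disjoint thetas, and these have the same tops as before.
We keep their roles and the pairs $(K_i,b_i)$, and call the relinking \emph{valid} if (E1)--(E3) still hold.
A valid relinking of an optimal system is an optimal system with the same nodes, and it has the same relinkings.

\begin{lemma}\label{lem:closed}
Every relinking of an optimal system that changes only one piece is valid.
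\end{lemma}
\begin{proof}
By Lemma~\ref{lem:bypass} and the preceding remark, we may assume that the piece changes by taking one bypass $B$.
Let the piece belong to a $(K,b)$-equipped path $P_i$ or to one of its bypasses, and let its label change by $\varepsilon$.
Let $T'$ be the union of $B$ and the subpath it replaces.
Since the first and last arcs of the piece are kept, $T'$ contains no node.
If the piece lies in a theta $T$, then $T'$ avoids the top of $T$, so its largest arc is smaller than that top.
In all cases, $T'$ is disjoint from the thetas not containing the piece.

\smallskip
(1)~Suppose that the piece lies in no theta.
Then $\varepsilon\in K$ by $(*)$, so (E1) is preserved, and no difference changes.

\smallskip
(2)~Suppose that the piece lies in an outer theta $T$ with difference $\delta$.
Assume first that it lies on $P_i$.
If $\varepsilon\notin K$, replacing $T$ by $T'$ gives a system of the same rank with a smaller top.
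So $\varepsilon\in K$, and (E1) and (E2) are preserved.

Assume next that the piece lies on the bypass of $T$.
Only (E2) can fail, and only if $\delta+\varepsilon\in K$.
In that case, reroute $P_i$ along the new bypass.
Its label changes by $\delta+\varepsilon$, so (E1) still holds.
Now $T'$ is a theta on the new path, with difference $-\varepsilon\notin K$.
Using it in place of $T$ gives the same rank and a smaller top, a contradiction.

\smallskip
(3)~Suppose that the piece lies in an inner theta $T$ of type $H$, so that its difference $\delta$ lies in $K\setminus H$.
We show that $\varepsilon\in H$.
Exchanging the two branches of $T$ changes $\psi(P_i)$ by $\delta$ and negates the difference, so it gives another optimal system.
Hence we may assume for this purpose that the piece lies on $P_i$.
Then $T'$ is a theta with difference $\varepsilon$ that can replace $T$.
By $(*)$, we have $\varepsilon\in K$.
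If $\varepsilon\notin H$, then $T'$ can serve as an inner theta of type $H$ and has a smaller top, a contradiction.
So $\varepsilon\in H$.
The new difference $\delta\pm\varepsilon$ lies in $K\setminus H$, and $\psi(P_i)$ changes by an element of $K$.
Thus (E1) and (E3) are preserved.
\end{proof}

We are now in a position to prove the main results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r_0$ bound the number of pieces of a system, and let $n_0$ bound the number of its thetas.
Both depend only on $k$ and $q$.
Put $m=kq+n_0q^2$.

For every $r\le r_0$, we try every sequence of $r$ triples $(a_j,a'_j,e_j)$ of arcs, and build a restricted instance as follows.
Detach $a_j$ from its tail and give it a new tail, the $j$th source.
Detach $a'_j$ from its head and give it a new head, the $j$th sink.
Delete the former tails and heads, with all arcs still attached to them.
Let $A_j$ consist of the remaining arcs that are not larger than $e_j$.
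These operations do not increase the genus.
Sequences that do not yield a restricted instance are skipped.

We apply Theorem~\ref{thm:closed} to each instance.
For each linkage it returns, we view its $r$ paths in $D$ and try all $(k+1)^r$ ways of assigning each of them to one of the $k$ terminal pairs or to none.
Whenever this gives a linkage of $D$, we add it to the list.
The total time is polynomial.

Now let labelings and forbidden sets be given, and suppose that some linkage avoids the forbidden sets.
Then an optimal system exists.
Consider the sequence in which $a_j$ and $a'_j$ are the first and last arcs of its $j$th piece, and $e_j$ is the top of the theta containing this piece, or the largest arc of $D$ if there is no such theta.
The linkages of the resulting instance are exactly the relinkings of the system.

Let $\cA$ be the family of valid relinkings.
It is nonempty, and it is closed by Lemma~\ref{lem:closed}.
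Condition (E1) forbids at most $q$ values for a sum of labels of pieces, since every forbidden value lies in $F_i$.
For each theta, (E2) or (E3) forbids a subset of $\Delta$ for a signed sum of labels of pieces.
So $\cA$ is $m$-defined, and Theorem~\ref{thm:closed} returns one of its members.
By Lemma~\ref{lem:contains}, some of the pieces of this member form a linkage avoiding the forbidden sets, and this linkage is in our list.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Find the set $Y$ of deleted vertices by exhaustive search.
Guess which vertices of $Y$ each path visits, in which order, and through which arcs.
What remains of the linkage is a collection of at most $k+h$ paths in $D-Y$ with known ends; guess their labels too.
Delete the vertices that form paths without arcs.
Apply Theorem~\ref{thm:main} to the other paths, forbidding for each of them all labels except the guessed one.
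For a cycle, guess one of its arcs and look for a path from its head to its tail.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that disjoint paths avoiding boundedly many labels can be found in polynomial time in digraphs of bounded genus, which answers Question~\ref{q:main}.
The degree of the polynomial grows very fast with $k$ and $q$, and we have not tried to optimize it.
We end with the cases that our proof does not reach.

\begin{question}
Does Theorem~\ref{thm:main} hold for digraphs on a fixed non-orientable surface, or for all digraphs whose underlying graph excludes a fixed minor?
\end{question}

Section~\ref{sec:reduction} uses the genus only through Theorem~\ref{thm:closed}, so it would be enough to extend that theorem.
An extension to excluded minors would also cover the classes treated in~\cite{CDGS}.

\begin{question}
Does Corollary~\ref{cor:finite} hold for finite non-abelian groups?
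\end{question}

Here one difficulty is that a linkage may cross an annulus of Lemma~\ref{lem:exchange} an unbounded number of times, and we used commutativity to collect the effects of these crossings.

Finally, Corollary~\ref{cor:finite} gives a polynomial-time test for a cycle of length divisible by $m$ in digraphs of bounded genus.
We do not settle the question of Arkin, Papadimitriou, and Yannakakis~\cite{APY} whether such a test exists for arbitrary digraphs when $m\ge3$.

\appendix
\section{Enumerating linkages up to homology}\label{sec:enum}

\begin{proof}[Proof of Lemma~\ref{lem:enum}]
Draw the dual graph, with one point in each face.
Call the terminals and the points of $R_0$ and $R_1$ \emph{marked}.
A \emph{curve system} $C$ consists of $r$ disjoint simple curves in general position with respect to the dual graph, the $i$th leading from $s_i$ to $t_i$.
Let $\varphi_C(a)$ be the word read along the dual edge of $a$, traversed from the left of $a$ to its right.
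A crossing of the $i$th curve contributes $x_i$ if it goes from the left of that curve to its right, and $x_i^{-1}$ otherwise.
If $C$ is a linkage $P$, then $\varphi_C=\varphi_P$.

During an isotopy, $\varphi_C$ changes only when a curve passes over the point of a face, and then it changes by a potential supported on that face.
So an isotopy fixing the marked points changes $\varphi_C$ by a potential equal to $1$ on $R_0$ and $R_1$.
It therefore suffices to list curve systems that represent all linkages up to such isotopies, and to discard any function $\varphi_C$ that is not conservative.

Take a spanning tree of the barycentric subdivision of the embedding, and add at most $2g$ edges so that the complement is an open disc.
Delete unmarked leaves repeatedly and suppress unmarked vertices of degree two.
This leaves a graph with $O(g+r)$ edges that has all marked points as vertices.
Perturb it, fixing the marked points, so that it otherwise meets $D$ and the dual graph transversally, in polynomially many points.

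Cutting $\Sigma$ along this graph gives a polygon with $O(g+r)$ sides.
A linkage becomes a family of polynomially many disjoint chords, each end of which lies inside a side or at a corner corresponding to a terminal.
If some chord has both ends inside one side, an innermost such chord can be pushed across that side.
This isotopy fixes the marked points and reduces the number of chords.
We may thus assume that there is no such chord.

Since the chords do not cross, the curve system is now determined up to isotopy by the number of chords joining each pair of sides or corners.
There are boundedly many such numbers, and each is polynomially bounded.
We try all choices, draw the chords, and glue the sides.
Whenever the result is a curve system $C$, we compute $\varphi_C$.
\end{proof}

\end{document}
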